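\documentclass[reprint,secnumarabic,amssymb,nobibnotes,nofootinbib,aps,prd,onecolumn]{revtex4-2}
\usepackage{amsmath}

\begin{document}

\title{Unitary evolution of a closed many-component Fermi gas leads to \\ non-coherent kinetics and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that non-coherent evolution follows from the Schr\"odinger equation for a class of closed weakly interacting systems. They are three-dimensional Fermi gases with a momentum cutoff and many species, coupled by a time-independent two-body interaction along a network without short cycles. No averaging over phases or couplings is performed, and the initial state may be a single microstate far from equilibrium. In the limit of weak coupling and many species, on every finite interval of kinetic time, different histories of any finite set of occupation numbers cease to interfere. Their probabilities are those of independent Markov processes with golden-rule rates, and the mean occupation numbers obey the nonlinear quantum Boltzmann equation. Apart from degenerate cases, the process relaxes to a distribution in which configurations with equal particle number, momentum and energy are equally probable.
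\end{abstract}

\maketitle

\section{Introduction}

A gas in a sealed box relaxes to equilibrium, although its Schr\"odinger equation prefers no direction of time. Kinetic theory describes this relaxation by three statements. The occupation numbers jump at random, with rates given by the golden rule. Their mean values obey the quantum Boltzmann equation \cite{Nordheim}. Finally, microstates with the same conserved quantities become equally probable. The problem is to obtain these statements from the Hamiltonian.

The oldest approach is due to Pauli, who assumed that the phases of the amplitudes are random at all times \cite{Pauli}. Van Hove argued from perturbation theory that such an assumption is needed only at the initial moment \cite{VanHove}. Recently Meilakhs proposed that the phases in a closed system are lost because of finite spectral width, as they are in non-coherent light \cite{Meilakhs}. He obtained a Markov equation, called the equation of non-coherent evolution, and deduced from it equidistribution and the collision integral. In that derivation the averaging over phases is imposed at every time step and is supported by the optical analogy. The independence of occupation numbers, which the collision integral requires, is a second assumption.

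Rigorous derivations exist for a small system attached to a reservoir \cite{Davies} and for a particle in a random potential \cite{EY}. In both cases the scattering medium is given in advance, and the kinetic equation is linear. In a closed gas the medium is the gas itself. For classical waves and hard spheres the resulting nonlinear problem has been solved for long times \cite{DH,DHM}.

Much less is known for quantum gases. The Boltzmann equation has been obtained assuming that the state remains quasi-free \cite{ESY}, studied term by term in perturbation theory \cite{BCEP,LS}, and approached in a scaling different from the kinetic one \cite{CC}. The strongest result we know on the kinetic time scale is due to Madsen, Nam, Spohn and Tran \cite{MNST}. They prove that the two-point time correlation of lattice fermions decays at the rate predicted by kinetic theory. Their theorem concerns a Gibbs state, dimension at least four, and a short kinetic time. The occupation numbers are constant in a Gibbs state, so the nonlinear equation itself is left open there.

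Another line of research simplifies the problem by giving the particles many components \cite{SY,Chowdhury}. Formal summation of diagrams then gives closed equations with memory, of the Kadanoff--Baym type \cite{KB,RS}. Prakash showed by a cavity expansion that the equilibrium version of these equations also arises on deterministic, locally tree-like networks of interactions \cite{Prakash}. A rigorous cavity method has been used to compute the free energy of the Sachdev--Ye--Kitaev model at high temperature \cite{Gamarnik}.

In the present paper we take a many-component gas on such a network and prove all three statements of kinetic theory for any finite set of its single-particle states. Both assumptions of Ref.~\cite{Meilakhs} become consequences of unitary evolution. The result holds in three dimensions, arbitrarily far from equilibrium, and for arbitrarily long kinetic times. It covers the joint statistics at several times, which is what the Markov property means. To our knowledge this is the first derivation of the nonlinear quantum Boltzmann equation for all kinetic times from a time-independent two-body Hamiltonian. The price is the large number of species, and we do not solve the problem for a one-component gas.

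The proof has two ingredients. The first is a real-time form of the cavity expansion, with explicit errors and for correlation functions of every order. The second is a bound on the memory of the resulting equations. Bounds through the $L^3$ norm of free waves go back to Refs.~\cite{HL,LS}. We observe that a Fourier restriction theorem of Guth \cite{Guth} gives such a bound in three dimensions without any smoothness in momentum. This lets us replace the expansion in the coupling constant by a stability estimate, which is not limited to short times.

\section{Decay of interference}

In this section we study the sums of oscillating exponents through which finite spectral width acts. No many-body dynamics is involved yet.

We set $\hbar=1$ and $\varepsilon_k=|k|^2$, and restrict momenta to the closed unit ball $B\subset\mathbb R^3$. Functions on $B$ are extended by zero. We denote by $\mathcal R$ the Banach algebra of bounded, almost everywhere continuous functions on $B$, with the supremum norm. In the periodic box $\mathbb T=[-L/2,L/2]^3$ the allowed momenta form the set $\Lambda=B\cap(2\pi/L)\mathbb Z^3$.

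The pair potential $v$ is a real, even, finite signed measure on $\mathbb R^3$. This includes integrable potentials and the contact interaction. We write $\|v\|$ for its total variation, $\hat v(q)=\int e^{-iq\cdot y}v(dy)$, and $\nu=v*v$. We fix an arbitrary $T>0$, on which the constants $C$ may depend.

Consider a collision $k,k_2\leftrightarrow k_3,k_4$. Here $k_2=k_3+k_4-k$, and the energy mismatch is $\Omega=\varepsilon_k+\varepsilon_{k_2}-\varepsilon_{k_3}-\varepsilon_{k_4}$. Two amplitudes of this process, separated by a time $u$, interfere with the phase $e^{i\Omega u}$. Summation over collisions with bounded weights $\phi_j$ gives the interference term
\begin{equation}
I_k(u;\phi_2,\phi_3,\phi_4)=\int\frac{dk_3\,dk_4}{(2\pi)^6}\,\hat v(k-k_3)^2e^{i\Omega u}\,\overline{\phi_2(k_2)}\,\phi_3(k_3)\,\phi_4(k_4).
\label{Int}
\end{equation}
Its counterpart in the box, $I^L_k$ with $k\in\Lambda$, has $L^{-6}\sum_{k_3,k_4\in\Lambda}$ in place of the integral. We introduce the free waves
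\begin{equation}
E\phi(u,x)=\int\frac{dp}{(2\pi)^3}\,\phi(p)e^{i(p\cdot x-u\varepsilon_p)},\qquad
E_L\phi(u,x)=\frac1{L^3}\sum_{p\in\Lambda}\phi(p)e^{i(p\cdot x-u\varepsilon_p)}.
\end{equation}
By the convolution theorem,
\begin{equation}
I_k(u)=e^{iu\varepsilon_k}\int\nu(dy)\int dx\;e^{-ik\cdot(x-y)}\,\overline{E\phi_2(u,x)}\,E\phi_3(u,x-y)\,E\phi_4(u,x),
\label{Position}
\end{equation}
and H\"older's inequality gives
\begin{equation}
\sup_k|I_k(u)|\le\|v\|^2\prod_{j=2}^4\|E\phi_j(u,\cdot)\|_{L^3(\mathbb R^3)}.
\label{Holder}
\end{equation}
The same two formulas hold for $I^L$, with $E_L$ and $\mathbb T$.

We now use Theorem 1.1 of Ref.~\cite{Guth} in dimension four. It states that $\|E\phi\|_{L^q(\mathbb R^4)}\le C_q\|\phi\|_{L^q}$ for $q>14/5$ and $\phi$ supported in the unit ball. By rescaling, the same is true in any fixed ball. Taking $q=3$ and applying H\"older's inequality in $u$, we get
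\begin{equation}
\|E\phi\|_{L^3(\mathbb R^4)}\le C\|\phi\|_{L^3},\qquad
\int_{-\infty}^\infty\sup_k|I_k(u)|\,du\le C\prod_{j=2}^4\|\phi_j\|_{L^3}.
\label{Guth}
\end{equation}
Thus interference lasts a finite time, even for rough weights. We need to carry this fact over to the box, for $|u|\le TL$, and then to weights that depend on time. Define
\begin{equation}
N_U(\phi)=\Big(\int_{U\le|u|\le TL}du\int_{\mathbb T}dx\,|E_L\phi(u,x)|^3\Big)^{1/3}.
\end{equation}

First, let $[p]$ be the lattice momentum nearest to $p$. Then $E_L\phi$ is the integral over $dp/(2\pi)^3$ of
\[
\phi([p])\,e^{i(p\cdot x-u\varepsilon_p)}\exp\Big(i\frac xL\cdot L([p]-p)+i\frac uL\,L(\varepsilon_p-\varepsilon_{[p]})\Big).
\]
The four quantities $x/L$, $u/L$, $L([p]-p)$ and $L(\varepsilon_p-\varepsilon_{[p]})$ are bounded independently of $L$. We expand the last exponent in a power series and apply Eq.~\eqref{Guth} to each term. The series of norms converges, so
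\begin{equation}
N_0(\phi)\le C\Big(L^{-3}\sum_{p\in\Lambda}|\phi(p)|^3\Big)^{1/3}\le C\max_\Lambda|\phi|.
\label{Box}
\end{equation}

Second, for every compact set $\mathcal K\subset\mathcal R$,
\begin{equation}
\lim_{U\to\infty}\limsup_{L\to\infty}\sup_{\phi\in\mathcal K}N_U(\phi)=0.
\label{Tail}
\end{equation}
To see this, take first a smooth $\phi$ supported inside $B$. Poisson summation gives $E_L\phi(u,x)=\sum_{j\in\mathbb Z^3}E\phi(u,x+Lj)$. Stationary phase gives $|E\phi(u,x)|\le C|u|^{-3/2}$, and integration by parts gives $|E\phi(u,x)|\le C|x|^{-4}$ for $|x|\ge3|u|$. Hence $|E_L\phi|\le C|u|^{-3/2}$ for $|u|\le TL$. The norm of $E_L\phi(u,\cdot)$ in $L^2(\mathbb T)$ is bounded, and therefore $N_U(\phi)^3\le CU^{-1/2}$. A general $\phi\in\mathcal R$ is approximated in $L^3$ by such smooth functions. The Riemann sums in Eq.~\eqref{Box} converge for the difference, so the error is small for large $L$. Covering $\mathcal K$ by finitely many small balls makes the statement uniform.

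Third, for fixed $U$,
\begin{equation}
I^L_k(u)-I_k(u)\to0\quad(L\to\infty),\qquad\text{uniformly in }k\in\Lambda,\ |u|\le U,\ \phi_j\in\mathcal K.
\label{Riemann}
\end{equation}
For smooth weights this is the convergence of Riemann sums. The same approximation extends it to $\mathcal K$, because $|I|$ and $|I^L|$ are bounded by a constant times the integral, or the Riemann sum, of any one $|\phi_j|$, times the suprema of the other two.

Finally, let the weights depend on $u$, continuously and with a piecewise continuous derivative, on an interval $\mathcal A\subset[-TL,TL]$ containing zero. We write $\phi(u)=\phi(0)+\int_0^u\phi'(u')du'$ in Eq.~\eqref{Holder}, and use the inequalities of H\"older and Minkowski. This gives
\begin{equation}
\int_{\mathcal A\cap\{|u|\ge U\}}\max_k\big|I^L_k(u;\phi_2(u),\phi_3(u),\phi_4(u))\big|\,du
\le\|v\|^2\prod_{j=2}^4\Big[N_U(\phi_j(0))+\int_{\mathcal A}N_U(\phi_j'(u))\,du\Big].
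\label{Envelope}
\end{equation}
So an envelope that varies slowly does not restore interference.

The time integral of the interference term defines the transition rates. For a real bounded function $f$ we put
\begin{equation}
z^<[f](k)=\int_0^\infty I_k(u;1-f,f,f)\,du,\qquad
z^>[f](k)=\int_0^\infty I_k(u;f,1-f,1-f)\,du,\qquad
\Gamma^\lessgtr=2\,\mathrm{Re}\,z^\lessgtr.
\label{Rates}
\end{equation}
Throughout the paper a superscript $+$ denotes the sum of the two components, as in $\Gamma^+=\Gamma^<+\Gamma^>$. The term $I_k(u)$ is continuous in $k$, so the rates are continuous on $B$ by Eq.~\eqref{Guth} and dominated convergence.

For nonnegative weights, $I_k(u)$ is the Fourier transform of a positive distribution of the mismatch $\Omega$. Since $I_k$ is integrable, this distribution has a continuous density, and $\int I_k\,du$ is $2\pi$ times its value at zero. This integral is therefore nonnegative and increases with each weight. For real weights in $\mathcal R$, polar coordinates around $(k+k_2)/2$ give
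\begin{equation}
\int_{-\infty}^\infty I_k\,du=\int dk_2\int_{S^2}d\omega\,\frac{|k-k_2|}{8(2\pi)^5}\,\hat v(k-k_3)^2\phi_2(k_2)\phi_3(k_3)\phi_4(k_4),\qquad
k_{3,4}=\frac{k+k_2\pm|k-k_2|\,\omega}2.
\label{Golden}
\end{equation}
The passage to $\Omega=0$ is legitimate because the maps $k_2\mapsto k_{3,4}$ have nonzero Jacobians almost everywhere, so almost all collisions avoid the discontinuities of the weights. Equation \eqref{Golden} is the golden rule. The rate $\Gamma^<$ fills an empty state, and $\Gamma^>$ empties a filled one.

The quantum Boltzmann equation reads
\begin{equation}
\partial_\tau f=\Gamma^<[f]\,(1-f)-\Gamma^>[f]\,f,\qquad f(0)=f_0.
\label{Boltzmann}
\end{equation}
For $f_0\in\mathcal R$ with $0\le f_0\le1$ it has a unique solution in $C^1([0,\infty);\mathcal R)$, and $0\le f\le1$. Indeed, the right side is locally Lipschitz in $\mathcal R$ by Eq.~\eqref{Guth}. If we truncate $f$ to $[0,1]$ inside the rates, they are nonnegative and the solution cannot leave $[0,1]$. The truncation is thus inactive and the solution is global. Below, $z^\lessgtr(\tau)$ and $\Gamma^\lessgtr(\tau)$ are evaluated on this solution.

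\section{Derivation of non-coherent evolution}

We turn to the physical system. The box contains finitely many species of fermions, labelled by $\alpha$. A mode is a pair $(\alpha,k)$ with $k\in\Lambda$, and $c_{\alpha k}$ is its annihilation operator. The species are connected by reactions $\alpha_1+\alpha_2\leftrightarrow\alpha_3+\alpha_4$. Each reaction is a quadruple $e=(\alpha_1,\alpha_2,\alpha_3,\alpha_4)$ of distinct species, and each species takes part in exactly $D$ reactions. The Hamiltonian is
\begin{equation}
H=\sum_{\alpha,k}\varepsilon_kc^\dagger_{\alpha k}c_{\alpha k}+\sum_eV_e,\qquad
V_e=\frac\lambda{\sqrt D}\int_{\mathbb T}dx\int v(dy)\,\psi^\dagger_{\alpha_1}(x)\psi^\dagger_{\alpha_2}(x+y)\psi_{\alpha_4}(x+y)\psi_{\alpha_3}(x)+\mathrm{h.c.},
\label{Hamiltonian}
\end{equation}
where $\psi_\alpha(x)=L^{-3/2}\sum_{k\in\Lambda}e^{ik\cdot x}c_{\alpha k}$. All species enter on the same footing, and none of them is a reservoir.

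A cycle of length $j\ge2$ is a closed chain in which $j$ distinct species alternate with $j$ distinct reactions containing them. We consider any sequence of systems such that
\begin{equation}
\lambda\to0,\qquad L\ge\lambda^{-2},\qquad D\ge L^{20},\qquad\text{there is no cycle shorter than }D.
\label{Limit}
\end{equation}
Such networks exist for every $D$, because there are finite bipartite graphs with degrees $D$ and $4$ and arbitrarily large girth \cite{Furedi}. The second condition says that the box is at least comparable with the mean free path.

The initial state is the product over modes in which $(\alpha,k)$ is filled with probability $f_0(k)$ and is empty otherwise. Here $f_0\in\mathcal R$ and $0\le f_0\le1$. If $f_0$ takes only the values $0$ and $1$, this is a single microstate. Angular brackets denote expectation in the initial state. All times lie between $0$ and $t_*=T/\lambda^2\le TL$. Constants may depend on $v$, $f_0$, $T$ and the number of operators in a correlation function. Error terms refer to the limit \eqref{Limit} and are uniform in the modes and the times.

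The qualitative picture is as follows. A single reaction is so weak that it can be treated perturbatively over the whole time $t_*$, while all other reactions are kept exactly. Without this reaction its four participants are independent, since the network has no short cycles. This gives closed equations with memory. The results of Section II then show that the memory is short.

We begin by separating the fast oscillations:
\begin{equation}
a_{\alpha k}(t)=e^{i\varepsilon_kt}e^{iHt}c_{\alpha k}e^{-iHt},\qquad
g^<_{\alpha k}(t,s)=\langle a^\dagger_{\alpha k}(s)a_{\alpha k}(t)\rangle,\qquad
g^>_{\alpha k}(t,s)=\langle a_{\alpha k}(t)a^\dagger_{\alpha k}(s)\rangle.
\end{equation}
Clearly $|g^\lessgtr|\le1$ and $g^\lessgtr(s,t)=\overline{g^\lessgtr(t,s)}$. The operator $V_e$ is unchanged by the permutations $(1234)\to(2143)$ and $(1234)\to(3412)$ of its species. So we may list a chosen species $\alpha$ first in each of its reactions, and write
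\begin{equation}
V_e=\frac\lambda{\sqrt D}\sum_k\big(c^\dagger_{\alpha k}b_{ek}+b^\dagger_{ek}c_{\alpha k}\big),\qquad
b_{ek}=\frac1{L^3}\sum_{k+k_2=k_3+k_4}\hat v(k-k_3)\,c^\dagger_{\alpha_2k_2}c_{\alpha_4k_4}c_{\alpha_3k_3}.
\label{Force}
\end{equation}
Since $\|\psi_\alpha(x)\|^2=|\Lambda|/L^3\le1$, the position representation gives
\begin{equation}
\|b_{ek}\|\le\|v\|L^{3/2},\qquad\|V_e\|\le w:=2\|v\|\lambda L^3D^{-1/2}.
\end{equation}
With $b_{ek}(t)=e^{i\varepsilon_kt}e^{iHt}b_{ek}e^{-iHt}$, the Heisenberg equation is $\dot a_{\alpha k}=-i\lambda D^{-1/2}\sum_{e\ni\alpha}b_{ek}(t)$.

Let $X=X_1\cdots X_n$, where $X_j$ is $a$ or $a^\dagger$ of some mode at time $t_j$. We call the species of these modes tagged. Suppose that $X_i=a_{\alpha k}(t_i)$. Then
\begin{equation}
\partial_{t_i}\langle X\rangle=-\frac{i\lambda}{\sqrt D}\sum_{e\ni\alpha}\langle X_1\cdots X_{i-1}\,b_{ek}(t_i)\,X_{i+1}\cdots X_n\rangle.
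\label{Exact}
\end{equation}
Our first task is to express the right side through correlation functions of order $n$ and of order two.

Let $R=\lceil D^{3/4}\rceil$. We discard every reaction that contains no species within $R$ steps of a tagged one. The Lieb--Robinson bound for even fermionic interactions \cite{LR,NSY} controls the effect. For any operator $Y$ in Eq.~\eqref{Exact}, or any $c$ of a neighbor of $\alpha$, the change of $Y(t)$ in norm is at most
\begin{equation}
\|Y\|\sum_{j\ge R}\frac{(8Dwt)^j}{j!}.
\label{LR}
\end{equation}
Indeed, iteration of Duhamel's formula assigns the weight $(2wt)^j/j!$ to a chain of $j$ overlapping reactions. There are at most $(4D)^j$ chains starting at $Y$, and only those with $j\ge R$ reach a discarded reaction. We have $Dwt_*\le CL^{7/2}D^{1/2}\le CD^{27/40}\ll R$, so the sum is eventually below $e^{-R}$. This is negligible in all that follows. Each component of the remaining network has diameter $O(nR)$. If it had a cycle, it would have one of length $O(nR)\ll D$. Hence it is a tree.

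Removing a reaction $e=(\alpha,\alpha_2,\alpha_3,\alpha_4)$ now cuts off three branches, which contain $\alpha_2$, $\alpha_3$ and $\alpha_4$. We call $e$ exceptional if one of them contains a tagged species. At most $n$ of the $D$ reactions are exceptional. For any other $e$ we replace $V_e$ by $\theta V_e$ and expand the corresponding expectation in Eq.~\eqref{Exact} to first order in $\theta$. It contains $2n$ evolution operators, so its second derivative is at most $(2nwt_*)^2\|b_{ek}\|$.

At $\theta=0$ the three branches and the rest of the system evolve separately, and their states are independent. Each part conserves its own particle number and momentum, and its initial state commutes with both. Consequently the zeroth order vanishes, and $\langle b_{ep}(r)b_{ek}(t)\rangle=0$. For the same reason two-point functions in a branch are diagonal in momentum, and Eq.~\eqref{Force} gives
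\begin{align}
\langle b^\dagger_{ep}(r)b_{ek}(t)\rangle&=\delta_{pk}\,I^L_k\big(t-r;\,g^>_{\alpha_2}(t,r),g^<_{\alpha_3}(t,r),g^<_{\alpha_4}(t,r)\big),\nonumber\\
\langle b_{ek}(t)b^\dagger_{ep}(r)\rangle&=\delta_{pk}\,I^L_k\big(t-r;\,g^<_{\alpha_2}(t,r),g^>_{\alpha_3}(t,r),g^>_{\alpha_4}(t,r)\big),
\label{Noise}
\end{align}
with all quantities taken at $\theta=0$.

The first-order change of an operator $Y(t)$ is $i\int_0^t[V_e(r),Y(t)]\,dr$. Odd operators of different parts anticommute, so
\begin{align}
[V_e(r),b_{ek}(t)]&=\frac\lambda{\sqrt D}\sum_p\Big(a^\dagger_{\alpha p}(r)\{b_{ep}(r),b_{ek}(t)\}-\{b^\dagger_{ep}(r),b_{ek}(t)\}\,a_{\alpha p}(r)\Big),\nonumber\\
[V_e(r),X_j]&=\frac\lambda{\sqrt D}\sum_p\Big(b^\dagger_{ep}(r)\{a_{\alpha p}(r),X_j\}-\{a^\dagger_{\alpha p}(r),X_j\}\,b_{ep}(r)\Big).
\end{align}
In each line only the term with $b^\dagger_{ek}$ survives in the expectation. For the second line we bring $b^\dagger_{ek}$ and $b_{ek}$ together across $|i-j|-1$ odd factors, which gives the sign $(-1)^{i+j+1}$. The pair then factors out by Eq.~\eqref{Noise}.

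To write the result, we define the memory kernel
\begin{equation}
\sigma^\lessgtr_{\alpha k}[g](t,r)=\frac1D\sum_{e\ni\alpha}I^L_k\big(t-r;\,g^\gtrless_{\alpha_2}(t,r),g^\lessgtr_{\alpha_3}(t,r),g^\lessgtr_{\alpha_4}(t,r)\big).
\label{Kernel}
\end{equation}
Let $X^{(i)}(r)$ be $X$ with $X_i$ replaced by $a_{\alpha k}(r)$. Let $X^{(ij)}(r)$ be $X$ with $X_i$ deleted and $X_j$ replaced by $\{a_{\alpha k}(r),X_j\}$. Then, for the full dynamics,
\begin{align}
\partial_{t_i}\langle X\rangle={}&-\lambda^2\int_0^{t_i}\sigma^+_{\alpha k}[g](t_i,r)\,\langle X^{(i)}(r)\rangle\,dr\nonumber\\
&+\lambda^2\sum_{j\ne i}(-1)^{i+j+1}\int_0^{t_j}\sigma^\lessgtr_{\alpha k}[g](t_i,r)\,\langle X^{(ij)}(r)\rangle\,dr+O(\lambda^2/L),
\label{Hierarchy}
\end{align}
where $<$ is taken for $j<i$ and $>$ for $j>i$.

There are three contributions to the error. The Taylor remainders add up to at most
\[
C\lambda D^{1/2}L^{3/2}(wt_*)^2\le C\lambda^{-1}L^{15/2}D^{-1/2}\le C\lambda^2/L.
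\]
Restoring $\theta=1$ in the first-order terms changes each correlation function by $O(wt_*)$, at a total cost $C\lambda^2t_*\,wt_*\le C\lambda^{-1}L^3D^{-1/2}$. The exceptional reactions contribute $O(\lambda L^{3/2}D^{-1/2})$ to Eq.~\eqref{Exact} and $O(1/D)$ to the integrals in Eq.~\eqref{Hierarchy}. These errors are also $O(\lambda^2/L)$, and Eq.~\eqref{Hierarchy} is established.

For $n=2$ it is the Kadanoff--Baym equation
\begin{align}
\partial_tg^\lessgtr(t,s)&=\lambda^2K^\lessgtr[g](t,s)+O(\lambda^2/L),\nonumber\\
K^\lessgtr[g](t,s)&=-\int_0^t\sigma^+[g](t,r)\,g^\lessgtr(r,s)\,dr+\int_0^s\sigma^\lessgtr[g](t,r)\,g^+(r,s)\,dr,
\label{KBE}
\end{align}
valid for either order of $t$ and $s$. On the diagonal, $dg^\lessgtr(t,t)/dt$ is twice the real part of the same expression.

Our second task is to remove the memory. We compare $g$ with a function built from the solution of Eq.~\eqref{Boltzmann}, in the form suggested by the ansatz of Ref.~\cite{GKBA}. With $f^<=f$ and $f^>=1-f$, we put
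\begin{equation}
h^\lessgtr(t,s)=f^\lessgtr(\lambda^2s)\exp\Big(-\int_{\lambda^2s}^{\lambda^2t}z^+(\tau)\,d\tau\Big)\quad\text{for }t\ge s,\qquad h^\lessgtr(s,t)=\overline{h^\lessgtr(t,s)}.
\label{Ansatz}
\end{equation}
It is the same for all species, and $|h^\lessgtr|\le1$. Since $\partial_\tau f^\lessgtr=\Gamma^\lessgtr-\Gamma^+f^\lessgtr$, differentiation gives
\begin{equation}
\partial_th^\lessgtr(t,s)=\lambda^2\big[-z^+h^\lessgtr(t,s)+\mathbf 1_{t<s}\,\Gamma^\lessgtr h^+(t,s)\big],\qquad
\frac d{dt}h^\lessgtr(t,t)=2\lambda^2\,\mathrm{Re}\big[z^\lessgtr-z^+f^\lessgtr\big],
\label{Local}
\end{equation}
with the coefficients taken at $\tau=\lambda^2t$. For two-time functions and kernels, $\|\cdot\|$ will denote the maximum over $k\in\Lambda$ and over the two components.

Let us check that $h$ almost solves Eq.~\eqref{KBE}. The functions $h^\lessgtr(t,t)$ and $\lambda^{-2}\partial_rh^\lessgtr(t,r)$ depend continuously on the rescaled times on each side of the diagonal. They therefore lie in a compact subset of $\mathcal R$ that does not depend on $\lambda$. Equations \eqref{Box}, \eqref{Tail} and \eqref{Envelope} give
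\begin{equation}
\int_0^{t_*}\|\sigma[h](t,r)\|\,dr\le C,\qquad
\int_0^{t_*}\mathbf 1_{|t-r|\ge U}\,\|\sigma[h](t,r)\|\,dr\le\eta(U)+o(1),
\label{ShortMemory}
\end{equation}
where $\eta(U)\to0$ as $U\to\infty$. By Eq.~\eqref{Guth} and compactness, we may take $\eta(U)$ to bound the tails of the integrals \eqref{Rates} as well, for $\tau\le T$.

For $|t-r|\le U$ we may replace $h(t,r)$ by $h(t,t)$ and $h(r,s)$ by $h(t,s)$, with errors $O(\lambda^2U)$. We may also replace $I^L$ by $I$, by Eq.~\eqref{Riemann}. Let $t\ge U$. Up to an error $C\eta(U)+o(1)$, the first term of $K^\lessgtr[h]$ is then $-z^+h^\lessgtr(t,s)$. With the same accuracy, the second term is $0$ for $s\le t-U$, is $\Gamma^\lessgtr h^+(t,s)$ for $s\ge t+U$, and is $z^\lessgtr$ for $s=t$. This agrees with Eq.~\eqref{Local}. For given $s$ the remaining values of $t$ fill a length at most $3U$, on which both sides of the equation are $O(\lambda^2)$. Taking the limit \eqref{Limit} first and $U\to\infty$ afterwards, we find
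\begin{equation}
\epsilon:=\frac1L+\sup_s\int_0^{t_*}\big\|\partial_th(t,s)-\lambda^2K[h](t,s)\big\|\,dt
+\int_0^{t_*}\Big\|\frac d{dt}h(t,t)-2\lambda^2\,\mathrm{Re}\,K[h](t,t)\Big\|\,dt\to0.
\label{Residual}
\end{equation}

Next we show that a small residual implies a small difference $\zeta_\alpha=g_\alpha-h$. We write $\delta\sigma_\alpha=\sigma_\alpha[g]-\sigma[h]$ and introduce
\begin{equation}
M_1(t)=\max_\alpha\sup_{r,s\le t}\|\zeta_\alpha(r,s)\|,\qquad
M_2(t)=\max_\alpha\int_0^t\|\partial_r\zeta_\alpha(r,t)\|\,dr,\qquad
M_3(t)=\max_\alpha\int_0^t\|\delta\sigma_\alpha(t,r)\|\,dr.
\end{equation}
Both $\zeta$ and $\delta\sigma$ are complex conjugated when their time arguments are exchanged. The kernel \eqref{Kernel} is cubic in $g=h+\zeta$, so Eqs.~\eqref{Box} and \eqref{Envelope} with $U=0$ give
\begin{equation}
M_3\le C(M_1+M_2)(1+M_1+M_2)^2.
\label{Gron1}
\end{equation}
Since $|g^\lessgtr|\le1$, we also have, for each species,
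\begin{equation}
\|K[g](r,s)-K[h](r,s)\|\le C\int_0^{\max(r,s)}\Big(\|\delta\sigma_\alpha(r,r')\|+\|\sigma[h](r,r')\|\,\|\zeta_\alpha(r',s)\|\Big)dr'.
\label{KDiff}
\end{equation}
For $r\ge s$ this is at most $C[M_3(r)+M_1(r)]$, by Eq.~\eqref{ShortMemory}. We start from $\zeta(0,0)=0$, integrate along the diagonal to $(s,s)$, and then integrate in the first argument to $(r,s)$. The result is
\begin{equation}
M_1(t)\le C\epsilon+C\lambda^2\int_0^t[M_1(r)+M_3(r)]\,dr.
\label{Gron2}
\end{equation}
To bound $M_2$ we put $s=t$ in Eq.~\eqref{KDiff} and integrate over $r\le t$. By symmetry, the integral of $\|\delta\sigma_\alpha\|$ over the square $[0,t]^2$ is twice the integral over $r'\le r$. Using $\lambda^2t\le T$, we get
\begin{equation}
M_2(t)\le C\epsilon+C\lambda^2\int_0^tM_3(r)\,dr+CM_1(t).
\label{Gron3}
\end{equation}
Equations \eqref{Gron1}, \eqref{Gron2} and \eqref{Gron3} show that $M=M_1+M_2$ satisfies
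\begin{equation}
M(t)\le C\epsilon+C\lambda^2\int_0^tM(1+M)^2\,dr.
\end{equation}
The right side is continuous in $t$. As long as it is below one, Gr\"onwall's inequality bounds it by $C\epsilon e^{4CT}$. Since $\epsilon\to0$, it never reaches one before $t_*$, however large $T$ is. We conclude that
\begin{equation}
g^\lessgtr_{\alpha k}(t,s)=h^\lessgtr_k(t,s)+o(1),\qquad\int_0^t\|\sigma_\alpha[g](t,r)\|\,dr\le C.
\label{TwoPoint}
\end{equation}

Our third task concerns the higher correlation functions. Let $W_g(X)$ be the value assigned to $X$ by the fermionic Wick rule, with contractions $g^\lessgtr$ between $a$ and $a^\dagger$ of one mode and all other contractions zero. This rule has two algebraic properties. First, $W_g(X)$ is the sum over $j\ne i$ of $(-1)^{i+j+1}$, times the contraction of $X_i$ and $X_j$ in their original order, times $W_g$ of the remaining factors. Second, for single factors $A$, $A'$ and arbitrary products $Y$, $Y'$,
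\begin{equation}
W_g(Y\{A,A'\}Y')=W_g(\{A,A'\})\,W_g(YY'),
\label{Anticomm}
\end{equation}
because the pairings that do not join $A$ to $A'$ cancel. We differentiate the first property by means of Eq.~\eqref{KBE} and then apply the second. This shows that $W_g$ satisfies Eq.~\eqref{Hierarchy}, with the same kernel and the same order of error.

Let $\Xi(t)$ be the supremum of $|\langle X\rangle-W_g(X)|$ over all products of $n$ factors with times at most $t$. The Wick rule is exact in the initial state, so $\Xi(0)=0$. We move the time arguments along the path $\min(r,t_j)$, $0\le r\le t$. A moving argument is always the latest one, so the bound on the kernel in Eq.~\eqref{TwoPoint} applies to every integral in Eq.~\eqref{Hierarchy}. Factors $a^\dagger$ are handled by complex conjugation. All products on the right of Eq.~\eqref{Hierarchy} again have $n$ factors. Hence $\Xi(t)\le C/L+C\lambda^2\int_0^t\Xi\,dr$, and $\Xi(t_*)\le C/L$. Together with Eq.~\eqref{TwoPoint} this gives
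\begin{equation}
\langle X\rangle=W_h(X)+o(1).
\label{Wick}
\end{equation}

We can now compute the probabilities. Choose $p$ distinct modes, with momenta $k_1,\dots,k_p$. For a configuration $\mathsf x\in\{0,1\}^p$ of their occupation numbers, let $\Pi_{\mathsf x}(t)$ be the corresponding Heisenberg projector. For times $t_1\le\dots\le t_m$ and a history $\mathbf x=(\mathsf x_1,\dots,\mathsf x_m)$ we put
\begin{equation}
\mathcal C_{\mathbf x}=\Pi_{\mathsf x_m}(t_m)\cdots\Pi_{\mathsf x_1}(t_1).
\end{equation}
Then $\langle\mathcal C^\dagger_{\mathbf x}\mathcal C_{\mathbf x}\rangle$ is the probability that successive measurements give this history. For $\mathbf y\ne\mathbf x$, the quantity $\langle\mathcal C^\dagger_{\mathbf y}\mathcal C_{\mathbf x}\rangle$ is the interference between two histories \cite{GMH}.

The projectors are polynomials in the operators $\hat n=a^\dagger a$, so Eq.~\eqref{Wick} applies. On such even factors $W_h$ is a product over modes, and it suffices to treat one mode. By Eq.~\eqref{Anticomm} and $h^+(t,t)=1$, the anticommutation relations at equal times hold inside $W_h$. Hence so does $\Pi_{\mathsf y}(t)\Pi_{\mathsf x}(t)=\delta_{\mathsf{xy}}\Pi_{\mathsf x}(t)$.

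For $t\ge s$ we write $a(t)=\gamma\,a(s)+d$, where $\gamma=h^+(t,s)$. Equation \eqref{Ansatz} gives $h^\lessgtr(t,s')=\gamma\,h^\lessgtr(s,s')$ for all $s'\le s$. So $d$ and $d^\dagger$ have zero contraction with every operator at a time not later than $s$, and $W_h(d^\dagger d)=f(\lambda^2t)-|\gamma|^2f(\lambda^2s)$. If $Y$ and $Y'$ contain only such earlier operators, it follows that
\begin{equation}
W_h\big(Y\hat n(t)Y'\big)=W_h\Big(Y\big[f(\lambda^2t)+|\gamma|^2\big(\hat n(s)-f(\lambda^2s)\big)\big]Y'\Big),\qquad
|\gamma|^2=\exp\Big(-\int_{\lambda^2s}^{\lambda^2t}\Gamma^+d\tau\Big).
\label{Step}
\end{equation}
The expression in square brackets solves $\partial_\tau P=\Gamma^<(1-P)-\Gamma^>P$ with the initial value $\hat n(s)$. It is therefore the conditional probability of occupation for a two-state Markov chain with these rates.

In $W_h(\mathcal C^\dagger_{\mathbf y}\mathcal C_{\mathbf x})$ the two latest projectors are adjacent, and they force $\mathsf y_m=\mathsf x_m$. Equation \eqref{Step} replaces the remaining projector by a function of $\hat n(t_{m-1})$. This function stands between two projectors at time $t_{m-1}$, so it forces $\mathsf y_{m-1}=\mathsf x_{m-1}$ and yields the transition probability from $\mathsf x_{m-1}$ to $\mathsf x_m$. We repeat the argument down to $t_1$, where $W_h(\hat n(t_1))=f(\lambda^2t_1)$. We have arrived at the main result.

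\emph{Fix $v$, $f_0$, $T$, $p$ and $m$. In the limit \eqref{Limit}, uniformly in the choice of the $p$ modes and of the times $0\le t_1\le\dots\le t_m\le T/\lambda^2$,}
\begin{equation}
\langle\mathcal C^\dagger_{\mathbf y}\mathcal C_{\mathbf x}\rangle=\delta_{\mathbf{xy}}\,\mathbb P(\mathbf x)+o(1).
\label{Main}
\end{equation}
\emph{Here $\mathbb P(\mathbf x)$ is the probability that a Markov process visits $\mathsf x_1,\dots,\mathsf x_m$ at the times $\lambda^2t_1,\dots,\lambda^2t_m$. The process starts from independent occupation numbers with means $f_0(k_i)$, and its master equation is}
\begin{equation}
\partial_\tau\mathcal P=\sum_{i=1}^p\mathcal Q_i(\tau)\,\mathcal P,\qquad
\mathcal Q_i(\tau)=\begin{pmatrix}-\Gamma^<(\tau,k_i)&\Gamma^>(\tau,k_i)\\ \Gamma^<(\tau,k_i)&-\Gamma^>(\tau,k_i)\end{pmatrix},
\label{Master}
\end{equation}
\emph{where $\mathcal Q_i$ acts on the $i$-th occupation number and the rates are evaluated on the solution of Eq.~\eqref{Boltzmann}.}

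Equation \eqref{Master} is the equation of non-coherent evolution for the chosen modes. Averaging over their phases at the times $t_1,\dots,t_{m-1}$, as prescribed in Ref.~\cite{Meilakhs}, amounts to deleting the terms with $\mathbf y\ne\mathbf x$ from the final probabilities. Equation \eqref{Main} shows that unitary evolution has already made these terms vanish.

\section{Consequences for statistical mechanics}

The Boltzmann equation follows at once. Equation \eqref{Main} with $p=m=1$ gives
\begin{equation}
\sup_{\tau\le T}\max_{\alpha,k}\big|\langle\hat n_{\alpha k}(\tau/\lambda^2)\rangle-f(\tau,k)\big|\to0.
\label{Mean}
\end{equation}
With $p=2$ it shows that the covariance of any two distinct occupation numbers tends to zero. Hence, for real $\phi\in\mathcal R$, the macroscopic observable $L^{-3}\sum_k\phi(k)\hat n_{\alpha k}$ has vanishing variance. A single measurement of it gives $(2\pi)^{-3}\int\phi f\,dk$, to any fixed accuracy, with probability tending to one.

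We next consider the second law. Let $\mu$ be the measure on collisions with all four momenta in $B$, obtained by integrating the measure in Eq.~\eqref{Golden} over $k=k_1$. It is finite and invariant under $(1234)\to(2143)$ and $(1234)\to(3412)$. We write $f_j=f(k_j)$ and put
\begin{equation}
A=(1-f_1)(1-f_2)f_3f_4,\qquad A'=f_1f_2(1-f_3)(1-f_4).
\end{equation}
The symmetries of $\mu$ give
\begin{equation}
\int\phi\,\partial_\tau f\,dk=\int\phi(k_1)(A-A')\,d\mu=\frac14\int\big[\phi(k_1)+\phi(k_2)-\phi(k_3)-\phi(k_4)\big](A-A')\,d\mu.
\label{Weak}
\end{equation}
So particle number, momentum and energy are conserved. For the entropy $S[f]=-\int_B[f\ln f+(1-f)\ln(1-f)]\,dk$ we take $\phi=\ln[(1-f)/f]$ and use $(A-A')\ln(A/A')\ge(A-A')^2$. We obtain
\begin{equation}
S[f(\tau_2)]-S[f(\tau_1)]\ge\frac14\int_{\tau_1}^{\tau_2}d\tau\int(A-A')^2\,d\mu.
\label{Entropy}
\end{equation}
The computation is valid if $f_0$ is bounded away from $0$ and $1$, since bounded rates preserve this property on finite intervals. For general $f_0$ we apply it to $\eta+(1-2\eta)f_0$ and let $\eta\to0$, using continuous dependence on the initial data. By Eq.~\eqref{Mean}, $S/(2\pi)^3$ is the limit of the sum of the Gibbs entropies of the modes of one species, per unit volume.

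It remains to prove equidistribution. We assume $\hat v(0)\ne0$, and that $S[f(\tau)]>0$ for some $\tau$. If the second condition fails, $f(\tau)$ takes only the values $0$ and $1$ almost everywhere, and by continuity in $\tau$ it is stationary. So we exclude only frozen states, such as a filled Fermi sphere. For example, with a contact interaction, the microstate made of two small filled balls around $\pm k_0$, $|k_0|=1/2$, is allowed, since collisions between the balls fill new states. Our argument follows the entropy and weak-limit method of Refs.~\cite{Lu,LW}. We give it in full, because those papers treat the equation without a momentum cutoff.

For real bounded functions define $J(\phi_1,\phi_2,\phi_3,\phi_4)=\int\prod_j\phi_j(k_j)\,d\mu$. Equations \eqref{Golden} and \eqref{Position} give
\begin{equation}
J=\int dk\,\phi_1(k)\int I_k\,du=(2\pi)^3\int\nu(dy)\int du\,dx\;\big(\overline{E\phi_1}\,E\phi_3\big)(u,x-y)\,\big(\overline{E\phi_2}\,E\phi_4\big)(u,x).
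\label{Quartic}
\end{equation}
This holds first for continuous functions. It extends to bounded measurable ones by approximation, since the marginals of $\mu$ have bounded densities and $\|E\phi\|_{L^4}\le C\|\phi\|_{L^3}$. The last bound follows by interpolating Eq.~\eqref{Guth} with the trivial bound on $\sup|E\phi|$.

We need two properties of $J$. The first is weak continuity: $J$ is continuous under bounded weak convergence of three arguments when the fourth is fixed. Indeed, the three free waves converge pointwise and are bounded in $L^4$. Their product thus converges weakly in $L^{4/3}$, while the fourth wave is a fixed element of $L^4$. The second property is positivity. By Plancherel's theorem,
\begin{equation}
J(\phi,\phi,\phi,\phi)=\int du\int dq\;\hat v(q)^2\,\Big|\int e^{-iq\cdot x}|E\phi(u,x)|^2dx\Big|^2\ge0.
\label{Positive}
\end{equation}
The inequality is strict unless $\phi=0$ almost everywhere, because the integrand is continuous in $q$ and positive at $q=0$.

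The entropy is bounded, so Eq.~\eqref{Entropy} provides times $\tau_n\to\infty$ at which $\int(A-A')^2d\mu\to0$. Passing to a subsequence, we assume that $f^{(n)}=f(\tau_n)$ converges weakly to a function $F$, and that $(f^{(n)}-F)^2$ converges weakly to a function $\kappa\ge0$. The quartic terms cancel in
\begin{equation}
A-A'=f_3f_4(1-f_1-f_2)-f_1f_2(1-f_3-f_4),
\end{equation}
so each monomial omits one of the four momenta. We multiply by a product of four fixed test functions and use weak continuity. This shows that $F$ satisfies detailed balance, $A=A'$, almost everywhere with respect to $\mu$. Also $S[F]\ge\lim S[f^{(n)}]>0$, since $S$ is concave.

Let us identify $F$. Let $O$ be the relatively open subset of $B$ on which both rates $\Gamma^\lessgtr[F]$ are positive. For some $\eta>0$ the set where $\eta\le F\le1-\eta$ has positive measure. If $\chi$ is its indicator, both rates are at least $\eta^3\int I_k(u;\chi,\chi,\chi)\,du$. This is positive somewhere by Eqs.~\eqref{Quartic} and \eqref{Positive}, so $O$ is not empty. On $O$ detailed balance gives $F=\Gamma^</\Gamma^+$ after a change on a null set. Thus $F$ is continuous there, with $0<F<1$.

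Suppose that $O$ contains an open ball of radius $r$ around $k_0$. Let $r$ be so small that the doubled ball lies in $B$ and $\hat v(q)\ne0$ for $|q|\le r$. If $0<|k-k_0|<\sqrt2\,r$, we draw a square with the diagonal from $k_0$ to $k$. Its other two vertices $k_3$, $k_4$ lie in the original ball, and $k,k_0\leftrightarrow k_3,k_4$ is an allowed collision. By Eq.~\eqref{Golden} and monotonicity in the weights, both rates are positive at $k$. So $O$ contains the ball of radius $\sqrt2\,r$. If $O$ had a boundary point inside $B$, we could choose $k_0\in O$ close to it and take for $r$ the distance to the complement of $O$, which gives a contradiction. Hence $O$ contains the interior of $B$.

The function $\ell=\ln[(1-F)/F]$ is therefore continuous inside $B$. Detailed balance gives $\ell(k)+\ell(k+\xi+\xi')=\ell(k+\xi)+\ell(k+\xi')$ for all small orthogonal vectors $\xi$, $\xi'$. In the sense of distributions, the Hessian of $\ell$ then vanishes on every orthogonal pair, so $\partial_i\partial_j\ell=2\beta\,\delta_{ij}$ with a scalar $\beta$. For $i\ne j$ we have $2\partial_j\beta=\partial_i(\partial_i\partial_j\ell)=0$, so $\beta$ is constant. We obtain the Fermi--Dirac function
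\begin{equation}
F(k)=\frac1{\exp(\beta\varepsilon_k+\mathbf b\cdot k+b_0)+1}.
\label{FD}
\end{equation}
The rate $\Gamma^+[F]$ is positive on the whole closed ball, since every point of $B$ is a vertex of a small square whose other vertices are interior. Being continuous, it has a positive minimum.

Now we upgrade the weak convergence. Put $\phi_n=f^{(n)}-F$. By Eq.~\eqref{Weak} and the choice of $\tau_n$,
\begin{equation}
\int\phi_n\,\Gamma^<[f^{(n)}]\,dk-\int\phi_nf^{(n)}\,\Gamma^+[f^{(n)}]\,dk\to0.
\end{equation}
In the first integral we substitute $f^{(n)}=F+\phi_n$. By weak continuity every term tends to zero, except possibly $-J(\phi_n,\phi_n,\phi_n,\phi_n)$. The integrand of $\Gamma^+$ is $f_3f_4+f_2(1-f_3-f_4)$, in which each monomial omits a momentum, and $\phi_nf^{(n)}$ converges weakly to $\kappa$. So the second integral tends to $\int\kappa\,\Gamma^+[F]\,dk$. We arrive at
\begin{equation}
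J(\phi_n,\phi_n,\phi_n,\phi_n)+\int\kappa\,\Gamma^+[F]\,dk\to0.
\end{equation}
Both terms are nonnegative by Eq.~\eqref{Positive}. Hence $\kappa=0$, and $f^{(n)}\to F$ in $L^2$.

The entropy is monotone, so $S[f(\tau)]\to S[F]$ along all times. The functions $F$ and $f(\tau)$ have the same particle number, momentum and energy. Therefore $S[F]-S[f(\tau)]$ is the integral of the relative entropy of the two occupation probabilities, which is at least $2\|f(\tau)-F\|^2_{L^2}$ by Pinsker's inequality. Thus $f(\tau)\to F$ in $L^2$, and hence in $L^3$. By Eq.~\eqref{Guth} the rates converge uniformly to $\Gamma^\lessgtr[F]$. In the equation
\[
\partial_\tau(f-F)=-\Gamma^+[f](f-F)+\big(\Gamma^<[f]-\Gamma^+[f]F\big)
\]
the damping is eventually bounded below, and the last bracket tends to zero uniformly. So $f(\tau)\to F$ uniformly on $B$. Combining this with Eq.~\eqref{Main}, we have the second result.

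\emph{Suppose that $\hat v(0)\ne0$ and that $f_0$ is not, up to a null set, a stationary function with values $0$ and $1$. Take the limit \eqref{Limit} first and $\tau\to\infty$ afterwards. Then, uniformly in the choice of $p$ distinct modes,}
\begin{equation}
\langle\Pi_{\mathsf x}(\tau/\lambda^2)\rangle-\frac1Z\exp\Big[-\sum_{i=1}^p\mathsf x^i\big(\beta\varepsilon_{k_i}+\mathbf b\cdot k_i+b_0\big)\Big]\to0.
\label{Gibbs}
\end{equation}
\emph{Here $\mathsf x^i$ is the $i$-th occupation number, $Z$ is the normalization, and $\beta$, $\mathbf b$, $b_0$ are fixed by the particle number, momentum and energy of $f_0$.}

In particular, configurations of the chosen modes with the same particle number, momentum and energy become equally probable. This is so even when the whole system remains in a pure state.

\section{Summary and discussion}

We have derived non-coherent evolution from the Schr\"odinger equation of a closed many-component Fermi gas. The absence of interference between histories, the Markov property, the golden-rule rates and the independence of occupation numbers are all contained in Eq.~\eqref{Main}. The nonlinear Boltzmann equation, the growth of entropy and the equidistribution \eqref{Gibbs} follow from it.

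Let us return to the comparison with Ref.~\cite{Meilakhs}. The proof supports its proposal that finite spectral width destroys coherence without a heat bath, and it identifies the relevant width. It is the spread of the mismatch $\Omega$ over the possible collisions, which makes the interference term \eqref{Int} integrable. The energy width of the many-body state would not suffice by itself. The Hamiltonian \eqref{Hamiltonian} is invariant under time reversal, so the reversed state at time $t_*$ has the same energy distribution and evolves back toward lower entropy $S$. The direction of time is selected by the absence of correlations at the initial moment, which is the only statistical assumption we make.

We can also compare with Ref.~\cite{MNST}. If $f_0$ is a Fermi--Dirac function $F$, Eq.~\eqref{TwoPoint} reduces to $g^<(t,s)=Fe^{-\lambda^2z^+(t-s)}+o(1)$ for $t\ge s$. This is the counterpart, for our Hamiltonian, of the theorem proved there. Here it holds in three dimensions and for all kinetic times, and it extends to states out of equilibrium and to correlations of every order. Our result does not contain theirs, since they treat a single species.

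The main limitation is the size of the network. We have not optimized the conditions \eqref{Limit}, and the absence of short cycles requires a number of species that is at least exponential in $D$. The gas is homogeneous and has a momentum cutoff, and we obtain no rate of convergence. The number of observed modes is arbitrary but fixed, so we make no claim about the probability of a complete microstate of the entire system. Finally, the limit $\tau\to\infty$ is taken last, as recurrences in a finite system require.

The network is used only to derive Eq.~\eqref{Hierarchy}. The subsequent argument needs only that this equation hold with an error $o(\lambda^2)$, and proving this for networks with short cycles would extend all our conclusions to them. Another direction is the extension to bosons, where the operator bounds behind the cavity expansion must be replaced by bounds on moments.

\end{document}
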